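# On dispersive estimates for $N$-body Hamiltonians without zero resonance in dimensions one and two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ quantum particles of arbitrary masses in $\mathbb R^d$, $d=1,2$, interacting through Schwartz pair potentials of arbitrary size. We assume $H\ge\delta H_0$. This condition excludes bound states and zero resonances of the interacting subsystems, and it holds for all non-negative potentials. We prove that for every $\varepsilon>0$
$$\|e^{-itH}\|_{L^1\to L^\infty}\le C_\varepsilon |t|^{-dN/2}\langle t\rangle^{\varepsilon}.$$
The exponent $dN/2$ is optimal, and the estimate is false whenever $H$ has negative spectrum. The proof represents the wave operators as superpositions of Euclidean motions.

## 1. Introduction.

A system of $N$ particles in $\mathbb R^d$ is described by
$$H=H_0+V,\qquad H_0=-\sum_{j=1}^N\frac{\Delta_{x_j}}{2m_j},\qquad V=\sum_{i<j}V_{ij}(x_i-x_j).$$
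Throughout, the $V_{ij}$ are real Schwartz functions. The flows $U(t)=e^{-itH}$ and $U_0(t)=e^{-itH_0}$ are compared by the wave operators
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}U(-t)U_0(t).$$
If no subsystem has a bound state, then $W_\pm$ are unitary by asymptotic completeness ([SS], [Gr]; see also [HS]), and $U(t)=W_\pm U_0(t)W_\pm^*$. This $L^2$ statement does not tell us whether $U(t)$ inherits the free pointwise decay rate $|t|^{-dN/2}$.

For $N=2$ the question is well understood: see [JSS] for $d\ge3$, [We], [GS] for $d=1$, and [Sc] for $d=2$. The Lebesgue space theory of two-body wave operators goes back to [Ya], and the endpoint cases in dimensions one and two were recently treated in [HY], [CMY].

For $N\ge3$ one has weighted $L^2$ propagation estimates away from thresholds ([Sk], [HSS]) and a microlocal description of scattering at fixed energy [Va]. Hong [Ho] proved global Strichartz estimates for small potentials and $d\ge3$, and the removal of smallness is raised as a problem in [Zh].

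In dimensions one and two we know of no pointwise decay estimate at or near the free rate for $N\ge3$, apart from explicitly solvable models such as [TW]. Smallness does not help there, because the decay $|t|^{-d/2}$ of a single pair is not integrable. On the line, slow particles are almost totally reflected, so the low energy limit is a Dirichlet problem in polyhedral cones.

We first record what cannot be improved.

**Theorem 1.** *One always has $\|U(t)\|_{L^1\to L^\infty}\ge c|t|^{-dN/2}$. If $H$ has negative spectrum, then $\|U(t)\|_{L^1\to L^\infty}\ge c|t|^{-d(N-1)/2}$ for $|t|\ge1$.*

Our main goal is to show that $dN/2$ is the true decay exponent for $d=1,2$, for every $N$, when $H\ge\delta H_0$.

Our approach has a parallel in the work of Georgiev and Giammetta [GG] for one particle on the line. They split the kernel of $\varphi(\sqrt H/M)$, uniformly as $M\to0$, into a leading term and a remainder that decays away from the potential. The leading term consists of a direct and a reflected free kernel, cut off to half-lines. The absence of a zero resonance makes the reflection total in the limit, and $H$ can then be compared with $H_0$ one frequency at a time.

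In our setting the two motions $x\mapsto\pm x$ correspond to the whole Euclidean group, and the half-lines to regions in which only a proper subsystem interacts. We use approximations
$$W_\pm^*f(x)\simeq\int G_\lambda(x)\,f(\iota_\lambda x)\,d\mu(\lambda),\tag{1.1}$$
where the $\iota_\lambda$ are Euclidean motions. For two bodies in three dimensions, exact formulas of this shape are due to Yajima [Ya] and Beceanu and Schlag [BS]. Here neither Jost functions nor a convergent Born series is available. We obtain (1.1) by induction on subsystems, sorting trajectories by their least distance from total collision.

## 2. Assumptions and main results

From now on $d\in\{1,2\}$. We give $X=\mathbb R^{dN}$ the norm $|x|^2=\sum 2m_j|x_j|^2$, so that $H_0=-\Delta=|p|^2$ with $p=-i\nabla$.

The letters $\alpha,\beta$ denote pairs $(i,j)$ with $V_{ij}\not\equiv0$, and $X^\alpha$ is the orthogonal complement of $\{x_i=x_j\}$. The letters $a,b$ label the subspaces $X^a$ spanned by some of the $X^\alpha$. They are ordered by inclusion, and $0$ labels $\{0\}$. We write $X_a=(X^a)^\perp$, $x=x^a+x_a$, and
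$$H_a=H_0+\sum_{\alpha\le a}V_\alpha(x^\alpha)=H^a+|p_a|^2,\qquad U_a(t)=e^{-itH_a},\qquad W_a=\operatorname*{s-lim}_{t\to+\infty}U_a(-t)U_0(t).$$
The operators $H^a$ and $W_a$ act only on $x^a$.

Our assumption is that, for some $\delta>0$,
$$H\ge\delta H_0.\tag{2.1}$$
For $N=2$, $d=1$ and $V\not\equiv 0$, this is the spectral assumption of [GG]: no eigenvalue and no zero resonance.

Assumption (2.1) enters through two lemmas. In both, $a\neq0$, $n=\dim X^a$, and $A=\frac12(x\cdot p+p\cdot x)$ on $X^a$. The first contains a Mourre estimate that is uniform over all energies.

**Lemma 2.1.** *Assume (2.1). Then $H^a$ has no eigenvalues, and*
$$\|\nabla u\|+\sum_{\alpha\le a}\|\langle x^\alpha\rangle^{-d}u\|\le C\|(H^a)^{1/2}u\|.\tag{2.2}$$
*For every $\eta_0>0$ there is $\eta\in(0,\eta_0]$ such that, for all $M>0$, the projection $E=\mathbf 1(|\sqrt{H^a}/M-1|<\eta)$ satisfies*
$$E\,i[H^a,A]\,E\ge(2-\eta_0)M^2E,\qquad \|\nabla E\|\le(1+\eta_0)M.\tag{2.3}$$

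In particular, every $W_a$ is unitary. The second lemma replaces the low energy kernel estimate of [GG].

**Lemma 2.2.** *Assume (2.1). For $0<M\le1$, $\varepsilon>0$ and every multi-index $\gamma$,*
$$\|\partial^\gamma\mathbf 1(H^a\le M^2)\|_{L^2\to L^\infty}\le C_{\gamma,\varepsilon}M^{n/2-\varepsilon}.$$

For $M\ge1$, elliptic regularity bounds the same norm by $CM^{n/2+|\gamma|}$.

We identify a motion $\iota$ with the operator $f\mapsto f\circ\iota$ and consider operators
$$B=\int G_\lambda\,\iota_\lambda\,d\mu(\lambda),\tag{2.4}$$
where $\mu$ is a positive measure and the $G_\lambda$ are functions. Their norm on every $L^q$ is at most $\int\|G_\lambda\|_\infty d\mu$. Put $\|f\|_\Sigma=\|\langle x\rangle f\|+\|\nabla f\|$.

**Theorem 2.** *Assume (2.1) and let $\varepsilon,K>0$. For every $T\ge2$ there are operators $B_\pm$ of the form (2.4) with*
$$\int\|G_\lambda\|_\infty\,d\mu\le C_{\varepsilon,K}T^\varepsilon,\qquad \|(W_\pm^*-B_\pm)f\|\le C_{\varepsilon,K}T^{-K}\|f\|_\Sigma .$$

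**Theorem 3.** *Assume (2.1). For every $\varepsilon>0$ and all $t\ne0$,*
$$\|U(t)\|_{L^1\to L^\infty}\le C_\varepsilon|t|^{-dN/2}\langle t\rangle^\varepsilon.\tag{2.5}$$

**Corollary 1.** *Let $g_*=\sup\{g\ge0: H_0+gV\ge0\}\in[0,\infty]$. The conclusion of Theorem 3 holds for $H_0+gV$ if $0\le g<g_*$, and fails if $g>g_*$.*

Indeed, $H_0+gV\ge(1-g/g')H_0$ for $g<g'<g_*$, and Theorem 1 applies for $g>g_*$.

*Remark 2.3.* We do not remove the factor $\langle t\rangle^\varepsilon$ from (2.5), and we do not treat $g=g_*$. The factor $T^\varepsilon$ in Theorem 2 cannot be replaced by a constant, since one-dimensional wave operators can be unbounded on $L^1$ and $L^\infty$ [HY].

Section 3 proves Theorem 1. Section 4 contains the propagation estimates, and Section 5 proves Theorems 2 and 3. Lemmas 2.1 and 2.2 are proved in Section 6. The appendix contains a lemma on the free flow.

## 3. Counterexample for the free decay rate

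*Proof of Theorem 1.* Choose $h\in X_a$ with $h^\beta\ne0$ for all $\beta\not\le a$. The translates of $V$ by $Rh$ converge strongly, as operators, to $H_a-H_0$ when $R\to\infty$. So the translates of $U(t)$ converge strongly to $U_a(t)$, and
$$\|U_a(t)\|_{L^1\to L^\infty}\le\|U(t)\|_{L^1\to L^\infty}.$$
The choice $a=0$ gives the first claim.

If $H\not\ge0$, take $a$ minimal with $H^a\not\ge0$. By the HVZ theorem [HS], $H^a$ has a negative discrete eigenvalue, with an exponentially decaying eigenfunction $\psi$. Testing $U_a(t)$ on functions $\psi(x^a)f(x_a)$ gives the lower bound $c|t|^{-\dim X_a/2}$, and $\dim X_a\le d(N-1)$. ∎

## 4. Functional calculus kernels and their propagation

Fix $a\ne0$. Until the proof of Theorem 2 we work on $X^a$, with $n=\dim X^a$, $H=H^a$ and $W=W_a$. All labels are $\le a$, and $X_b,H_b,U_b,W_b$ are taken inside $X^a$.

Fix $\kappa\in(0,1)$, let $T\ge2$, and put
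$$\Lambda=T^\kappa,\qquad \rho(M)=\Lambda\max(1,1/M).$$
Frequencies $M$, their inverses, lengths and times are bounded by a fixed but arbitrary power of $T$, unless we say otherwise. All estimates are uniform in them. We use the following terms.

- $B\approx B'$ means $\|B-B'\|=O(T^{-K})$ for every $K$.
- A bounded family of operators $\psi$ *lives in* a spectral set, such as $|x|\le r$ or $A\ge\lambda$, if $\psi\approx P\psi$ for the corresponding projection $P$.
- A length $r$ is *large* if $r\ge c\rho(M)$. Then quantities that are $O(r^{-k})$ or $O((Mr)^{-k})$ for all $k$ are $\approx0$.

We write $\theta_r(x)=\theta(x/r)$. The letter $\Phi$ denotes an even function in $C_0^\infty(\mathbb R)$, equal to $1$ on a sufficiently long interval around $0$.

A smooth function, constant outside a compact set, is *adapted* if there is $\varepsilon_0>0$ such that, for every $\alpha$, its derivatives along $X^\alpha$ vanish where $|x^\alpha|\le\varepsilon_0$. Such functions come from [Gr], [Yf]. A compact set is *of type $b$* if it meets no $X_\beta$ with $\beta\not\le b$. A function is of type $b$ if its support is.

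Let $X^{b(x)}$ be the span of those $X^\alpha$ for which $x^\alpha=0$. Small balls around $x$ are of type $b(x)$, and on them an adapted function depends only on $x_{b(x)}$. If $x\neq0$, then $b(x)<a$. By compactness of the sphere, we can fix $\delta_0\in(0,1/100)$ such that every closed ball with centre $x\ne0$ and radius $20\delta_0|x|$ is of some type $b<a$.

**Lemma 4.1.** *Every open cover of a compact set has a subordinate partition of unity consisting of adapted functions.*

*Proof.* Adapted functions form an algebra. So it suffices to find, for each point $x_0$, an adapted $0\le\theta\le1$ with small support that equals $1$ near $x_0$. We use induction on $a$.

If $x_0\ne0$ and $b=b(x_0)$, take $\theta'(x^b)\theta''(x_b)$, where $\theta'$ is such a function for the origin of $X^b$ and $\theta''$ is an ordinary bump. From these we obtain an adapted $0\le\theta_1\le1$ that vanishes near $0$ and equals $1$ near a small sphere around $0$. For $x_0=0$, take $1-\theta_1$ inside the sphere and $0$ outside. ∎

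Fix an adapted $0\le\chi\le1$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$.

**Lemma 4.2.** *Let $F\in C_0^\infty((-v,v))$ be even, and let $\ell\ge2vM|s|$.*

(a) *If $\operatorname{dist}(\Omega,\Omega')\ge\ell$, then $\|\mathbf 1_{\Omega'}U(s)F(\sqrt H/M)\mathbf 1_\Omega\|\le C_k(M\ell)^{-k}$. This holds for any non-negative Schrödinger operator with bounded potential.*

(b) *If $\ell$ is large and $|x^\beta|\ge c\ell$ on the $\ell$-neighbourhood of $\Omega$ for all $\beta\not\le b$, then*
$$U(s)F(\sqrt H/M)\mathbf 1_\Omega\approx U_b(s)F(\sqrt{H_b}/M)\mathbf 1_\Omega.$$

(c) *If $\theta$ is adapted, $r$ is large, and an even $\tilde F\in C_0^\infty$ equals $1$ near $\operatorname{supp}F$, then*
$$(1-\tilde F(\sqrt H/M))\,\theta_r\,F(\sqrt H/M)\approx0.$$

*Proof.* As in [CGT], write $U(s)F(\sqrt H/M)=\int g(\sigma)\cos(\sigma\sqrt H)\,d\sigma$. Here $|g|\le CM$, and integration by parts gives $|g(\sigma)|\le C_kM(M|\sigma|)^{-k}$ for $|\sigma|\ge\ell$. Finite speed of propagation gives (a). For $|\sigma|\le\ell$, Duhamel's formula shows that the wave propagators of $H$ and $H_b$ differ by $O(\ell^{-k})$ on $L^2(\Omega)$. This gives (b).

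For (c), split $X^a$ into the exterior of a big ball, near which $\theta$ is constant, and finitely many small sets. Each small set has a neighbourhood of some type $b$ on which $\theta=\theta'(x_b)$, with $\theta'\in C_0^\infty(X_b)$. After dilating these sets by $r$, parts (a) and (b) reduce the claim to
$$(1-\tilde F(\sqrt{H_b}/M))\,\theta'(x_b/r)\,F(\sqrt{H_b}/M)\approx0.$$
This follows by Fourier inversion of $\theta'$, because $e^{i\xi\cdot x_b/r}$ changes $(H^b+|p_b|^2)^{1/2}$ by at most $|\xi|/r$. ∎

We also use *free propagation*. For $m\in C_0^\infty$, non-stationary phase shows that $U_0(s)m(p/M)$ moves supports by $2sM\operatorname{supp}m$, with error $O((M\ell)^{-k})$ at distance $\ell\ge cM|s|$. If $\omega\in X_b$ is a unit vector, the same holds for the coordinate $y=x\cdot\omega$ under $U_b(s)$.

We now fix the geometric constants. For each unit vector $\omega$, choose $e\in(0,1/100)$ so that the cone $|x-y\omega|\le12ey$ meets the planes $X_\beta$, $\beta\not\le b(\omega)$, only at $0$. Cover the unit sphere by finitely many balls with centres $\omega_\nu$ and radii $e_\nu^4$. Let $\vartheta^\nu$ be a subordinate adapted partition of unity near the sphere, and put
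$$b_\nu=b(\omega_\nu)<a,\qquad \Gamma_\nu=\{x:|x-y\omega_\nu|\le6e_\nu y\},\qquad y=x\cdot\omega_\nu .$$
Choose $\eta_0<\min e_\nu^4/100$ so that $\sum\vartheta^\nu=1$ for $||x|-1|\le6\eta_0$, and take $\eta$ from Lemma 2.1.

A *window* is an operator $\varphi=\phi(\sqrt H/M)$ with a fixed $\phi\in C_0^\infty((1-\eta,1+\eta))$, $0\le\phi\le1$. We say that $\psi$ lives in a window if $\psi\approx\varphi\psi$ for some window. By Lemma 4.2(c), this property survives any fixed number of multiplications by adapted functions at large scales.

**Lemma 4.3.** *Let $\rho$ be large, $\tau=\delta_0\rho/M$, and let $Q$ be $U(\tau)(1-\chi_\rho)$ or $(1-\chi_\rho)U(\tau)$. Let $\psi$ live in a window and in $|x|\le C_1\rho$. There are $C_2,l_0$, depending on $C_1$, such that:*

(a) *for $s\ge C_2\rho/M$, $U(s)\psi$ lives in $||x|-2Ms|\le12\eta_0Ms$;*

(b) *$Q^l\psi\approx U((l-l_0)\tau)Q^{l_0}\psi$ for $l\ge l_0$.*

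*Moreover:*

(c) *if $\psi$ is only assumed to live in a window, then $Q^l\psi$ lives in a window independent of $l$.*

*Proof.* By (2.2), the iterated commutators of $H$ with $A$ are form bounded by $CH$. So those of $(1+H/M^2)^{-1}$, and hence those of smooth functions of this operator, are bounded uniformly in $M$. The iterated commutators of $\theta_r$ with $A$ are uniformly bounded too. Any operator $B$ with this property satisfies
$$\|\mathbf 1(A\le\lambda)B\,\mathbf 1(A\ge\lambda+R)\|\le C_kR^{-k}.\tag{4.1}$$

We use the following theorem [HSS, Theorem 1.1]. Suppose that $P$ is bounded and self-adjoint, that all its iterated commutators with $A$ are bounded, and that $i[P,A]\ge v$ on the spectral subspace of an open interval $I$. Then, for $g\in C_0^\infty(I)$, $0<v'<v$ and $t>0$,
$$\|\mathbf 1(A\le\lambda+v't)e^{-itP}g(P)\mathbf 1(A\ge\lambda)\|\le C_kt^{-k}$$
uniformly in $\lambda$.

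Apply this to $P=f(H/M^2)$, where $f$ is smooth, non-decreasing, the identity on $[0,2]$ and constant on $[4,\infty)$. Uniformity in $M$ follows by applying it to direct sums over sequences of values of $M$. By (2.3),
$$\|\mathbf 1(A\le\lambda+(2-2\eta_0)M^2s)\,U(s)\varphi\,\mathbf 1(A\ge\lambda)\|\le C_k(M^2s)^{-k}.\tag{4.2}$$

Next we show that
$$\|\mathbf 1(|A|\ge(1+4\eta_0)MR)\,\varphi\,\mathbf 1(|x|\le R)\|\le C_k(MR)^{-k}.\tag{4.3}$$
We may assume that $h=(MR)^{-1}$ is small. Put $B=\varphi\mathbf 1(|x|\le R)$ and $\tilde B=\theta_R\tilde\varphi$. Here $\tilde\varphi$ is a window with $\tilde\varphi\varphi=\varphi$, and $0\le\theta\le1$ equals $1$ near the unit ball and vanishes for $|x|\ge1+\eta_0$. By Lemma 4.2(a) and (2.3),
$$\tilde BB=B+O(h^\infty),\qquad\|hA\tilde B\|\le1+3\eta_0.$$

Let $G=g(hA)$, where $g$ is a smooth increasing step function supported in $[q,\infty)$, $q>1+3\eta_0$. Let $G_1$ be another such operator, whose step function equals $1$ near $[q,\infty)$. Then
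$$GB=\mathbf 1(hA\ge q)\big(\tilde BGB+[G,\tilde B]B\big)+O(h^\infty).$$
The first term has norm at most $q^{-1}(1+3\eta_0)\|GB\|$ and can be absorbed. Also $\|[G,\tilde B]\|\le Ch$, and $[G,\tilde B](1-G_1)=O(h^\infty)$ by (4.1). Thus $\|GB\|\le Ch\|G_1B\|+O(h^\infty)$. Iterating, and repeating the argument for $-A$, we get (4.3).

By (4.3), $\psi$ lives in $A\ge-2C_1M\rho$. If $C_2$ is large, (4.2) shows that $U(s)\psi$ lives in $A\ge(2-3\eta_0)M^2s$. The adjoint of (4.3) then gives the lower bound on $|x|$ in (a). The upper bound is Lemma 4.2(a).

For (b), each factor $U(\tau)$ raises the lower bound for $A$ by $\frac32\delta_0M\rho$, by (4.2). Each factor $1-\chi_\rho$ lowers it by at most $\frac12\delta_0M\rho$, by (4.1). So for a fixed $l_0$, all the operators $U(i\tau)Q^{l_0}\psi$, $i\ge0$, live in a window and in $A\ge4M\rho$. Hence $\chi_\rho U(i\tau)Q^{l_0}\psi\approx0$ by (4.3). Now (b) follows from $\|Q\|\le1$ and
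$$Q^l=U(l\tau)-\sum_{i=0}^{l-1}Q^{l-1-i}U(\tau)\chi_\rho U(i\tau).\tag{4.4}$$
For (c), apply (4.4) to $\psi$ and use (b) for each $U(\tau)\chi_\rho U(i\tau)\psi$. Identity (4.4) is written for the first form of $Q$. For the second, the sum is $\sum_{i=1}^lQ^{l-i}\chi_\rho U(i\tau)$. ∎

The next lemma says that an escaping wave is governed by proper subsystems for all later times.

**Lemma 4.4.** *Let $\psi$ be as in Lemma 4.3(a). Let $s_1=C_3\rho/M$ with $C_3\ge2C_2$, $L=2Ms_1$, and $\psi_\nu=\vartheta^\nu_LU(s_1)\psi$. Then $U(s_1)\psi\approx\sum_\nu\psi_\nu$, and:*

(a) *$\psi_\nu$ lives in $p\cdot\omega_\nu\ge\frac9{10}M$ and in $H_{b_\nu}\le2M^2$;*

(b) *uniformly for all $s\in[0,\infty)$, $U(s)\psi_\nu\approx U_{b_\nu}(s)\psi_\nu$, and this operator lives in $\Gamma_\nu$;*

(c) *$W^*\psi_\nu\approx W_{b_\nu}^*\psi_\nu$.*

*The same holds with $Q^l\psi$ in place of $U(s_1)\psi$, for any sufficiently large fixed $l$ and a suitable $L\sim\rho$.*

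*Proof.* The decomposition follows from Lemma 4.3(a). We drop the index $\nu$ from $\omega,e,b$. By Lemma 4.2(b),(c), $\psi_\nu$ lives in $H_b\le(1+\eta)^2M^2$. Lemma 4.2(b) also gives
$$\psi_\nu\approx\vartheta^\nu_LU_b(es_1)\psi',\qquad \psi'=\phi(\sqrt{H_b}/M)\,U((1-e)s_1)\psi .$$
Here $\psi'$ lives in $y\le(1-e+e^4)L$, while $\vartheta_L^\nu$ is supported in $y\ge(1-e^4)L$. In time $es_1$, momenta with $p\cdot\omega\le(1-e^2/4)M$ increase $y$ by at most $(e-e^3/4)L$, which is too little. By free propagation, $\psi_\nu$ therefore lives in $p\cdot\omega\ge(1-e^2)M$. This proves (a).

Write $H_b=(p\cdot\omega)^2+H^\perp$, where $H^\perp\ge0$ acts on $\omega^\perp$. The two bounds just obtained show that $\psi_\nu$ lives in $H^\perp\le3e^2M^2$. So
$$\psi_\nu\approx\psi'':=m(p\cdot\omega/M)F(\sqrt{H^\perp}/M)\psi_\nu,$$
with $m\in C_0^\infty((3/4,2))$ and $F\in C_0^\infty((-2e,2e))$.

Put $L_s=L+2Ms$. By free propagation and Lemma 4.2(a), the part of $U_b(s)\psi''$ outside
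$$\{y\ge L_s/2,\ |x-y\omega|\le3eL_s\}\subset\Gamma_\nu$$
is $O((ML_s)^{-k})$ for all $s\ge0$. On this set $H-H_b=O(L_s^{-k})$. Hence $\int_0^\infty\|(H-H_b)U_b(s)\psi''\|\,ds\approx0$, and Duhamel's formula gives (b). Applying $U_0(-s)$ and letting $s\to\infty$ gives (c).

The last assertion follows from Lemma 4.3(b), on applying the above to $Q^{l_0}\psi$. ∎

By complex conjugation, Lemmas 4.3 and 4.4(a),(b) hold for negative times, with $p$ replaced by $-p$.

## 5. Structure of the wave operators and the dispersive estimate

**Definition 5.1.** A family $B$ belongs to $\mathcal A(r)$ if, for all $k$ and $K$, it differs by $O(T^{-K})$ from an operator (2.4) with
$$\int\|G_\lambda(r\,\cdot)\|_{W^{k,1}}\,d\mu=O(\Lambda^{C_k}).$$
The class $\mathcal B$ is defined in the same way, with the norm $\|G_\lambda\|_{W^{k,\infty}}$.

Here and below, exponents of $\Lambda$ must not depend on $\kappa$, on $K$, or on the power of $T$ that bounds the parameters. The implied constants may depend on all of these.

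Both classes are closed under products, adjoints, sums of $O(\log T)$ terms and norm-continuous averages. They are also closed under multiplication by superpositions of motions of total mass $O(\Lambda^C)$. Examples are $m(p/M)$ with $m\in C_0^\infty$, and $U_0(s)m(p/M)$ when $M^2|s|\le C\Lambda^C$. For $r\ge c\Lambda$ we have $\mathcal A(r)\subset\mathcal B$, and for $r\sim\Lambda$ we have $\mathcal B\mathcal A(r)\subset\mathcal A(r)$.

**Lemma 5.2.** (a) *If $B\in\mathcal A(r)$, $Mr\ge c$ and $|s|\le C\Lambda r/M$, then $U_0(-s)BU_0(s)\Phi(|p|/M)\in\mathcal A(r)$.*

(b) *$U_0(-s)U(s)\in\mathcal B$ for $|s|\le C$, and windows belong to $\mathcal B$ for $M\ge\Lambda$.*

*Proof.* (a) Motions commute with $U_0$, so it suffices to treat a multiplication operator $G$. Rescale to $r=1$. The left symbol of the resulting operator is $(e^{-is\Delta}G)(x+2sp)\Phi(|p|/M)$.

For $|s|\le C\Lambda$, the operator $e^{-is\Delta}$ maps $W^{k',1}$ to $W^{k,1}$ with norm $O(\Lambda^C)$, if $k'$ is large. So the symbol is a compactly supported function of $p/M$ with values in $W^{k,1}$, whose first $n+1$ derivatives are $O(\Lambda^C\|G\|_{W^{k',1}})$ for a suitable $k'$. Fourier inversion in $p$ gives (2.4), with translations as the motions.

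(b) We have $U_0(-s)VU_0(s)=\int e^{i\xi\cdot(x+2sp)}\,d\hat V(\xi)$, where the measure $\hat V$ has finite moments of all orders. The Dyson series gives the first claim, with no error term and no power of $\Lambda$.

By elliptic regularity, $\varphi\approx\Phi(|p|/\Lambda M)\varphi$. So, for a Schwartz function $g$,
$$\varphi\approx\int_{|s|\le M}g(s)\,\big[\Phi(|p|/\Lambda M)U_0(s/M^2)\big]\big[U_0(-s/M^2)U(s/M^2)\big]\,ds .$$
The first bracket is a convolution of mass $O((\Lambda\langle s\rangle)^C)$. ∎

We prove the following two statements together.

**Proposition 5.3.**

$(\mathrm I_a)$ *Let $r\ge c\Lambda$, and let $\theta\in C_0^\infty(X^a)$ be adapted and of both types $b$ and $b'$. Then*
$$W_b^*\,\theta_r\,W_{b'}\,\Phi(|p|/M)\in\mathcal A(r).$$
*This is uniform for $\theta$ in a bounded subset of $C_0^\infty$, provided the adaptedness and type conditions hold with a fixed margin.*

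$(\mathrm{II}_a)$ *$W^*$ satisfies the definition of $\mathcal B$, with the error measured in the norm $\Sigma\to L^2$.*

By Lemma 4.2 and intertwining, an additional, wider cutoff $\Phi(|p|/M)$ may be put on the left in $(\mathrm I_a)$ whenever $r$ is large. Statement $(\mathrm{II}_a)$ allows us to treat $W^*$ as an element of $\mathcal B$ in any product $W^*D$ with $\|D\|_{L^2\to\Sigma}\le CT^C$.

Both statements are trivial for $a=0$. We assume them for all labels smaller than $a$. Tensoring with the identity, we see that $(\mathrm{II}_b)$ holds on $X^a$ for $b<a$.

Also, *$(\mathrm I_a)$ holds when $b,b'<a$.* If $b'\le b$, expand $\theta$ in a Fourier series in $x_b$, multiplied by a fixed cutoff in $x_b$, and apply $(\mathrm I_b)$ to the coefficients. The case $b\le b'$ is the same.

In general, let $X^{b''}$ be spanned by the $X^\alpha$ contained in both $X^b$ and $X^{b'}$. Then $\theta$ is of type $b''$. Take an adapted $\tilde\theta$ of type $b''$ with $\tilde\theta\theta=\theta$, and write
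$$W_b^*\theta_rW_{b'}=(W_b^*\tilde\theta_rW_{b''})(W_{b''}^*\theta_rW_{b'}).$$
We may assume $M\ge1$, so a frequency cutoff can be inserted between the two factors.

**Lemma 5.4.** *Let $r$ be large, with $rM\le C\Lambda^2$. Let $D$ and $D^*$ both live in $|x|\le Cr$ and in $H\le CM^2$. Then $D\in\mathcal B$.*

*Suppose in addition that $D$ lives in $H_b\le CM^2$, that $D^*$ lives in $H_{b'}\le CM^2$, and that $(\mathrm{II}_b)$ and $(\mathrm{II}_{b'})$ hold. Then $W_b^*DW_{b'}\in\mathcal A(r)$.*

*Proof.* We have
$$D\approx D':=\chi_{Cr}\Phi(\sqrt H/M)\,D\,\Phi(\sqrt H/M)\chi_{Cr}.$$
Since $M\le C\Lambda$, Lemma 2.2 bounds each derivative of the kernel of $D'$ by $O(\Lambda^CM^n)$. The kernel is supported in a ball of radius $Cr$. Writing $D'f(x)=\int D'(x,x+h)f(x+h)\,dh$, we see that $D'\in\mathcal B$.

This kernel also has $L^1(dx\,dx')$ norm $O(\Lambda^CM^nr^{2n})=O(\Lambda^{C'}r^n)$. Up to $O(T^{-K})$,
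$$W_b^*DW_{b'}=\Phi(|p|/M)\,B_1D'B_2^*\,\Phi(|p|/M),$$
where $B_1,B_2$ have norm $O(\Lambda^C)$ on $L^1$. The kernel $k$ of the right side therefore satisfies $r^{|\gamma|}\|\partial^\gamma k\|_{L^1}=O(\Lambda^{C_\gamma}r^n)$. Take $G_h(x)=k(x,x+h)$ in (2.4). ∎

**Lemma 5.5.** *Let $\rho$ be large, let $b,b'<a$, and let $l\ge1$ be fixed. Consider*
$$\mathcal C=\theta^l_\rho\,U(t_l)\varphi_l\,\theta_\rho^{l-1}\cdots U(t_1)\varphi_1\,\theta^0_\rho,\qquad 0\le t_j\le C\rho/M,\quad t=\textstyle\sum t_j .$$
*Here the $\varphi_j$ are windows, the $\theta^j\in C_0^\infty$ are adapted, $\theta^l$ is of type $b$, and $\theta^0$ is of type $b'$. Then*
$$U_0(-t)W_b^*\,\mathcal C\,W_{b'}\in\mathcal A(\rho)$$
*in each of the following cases:*

(i) *all $t_j\le\delta_0\rho/M$, and all $\theta^j$ vanish for $|x|\le1/2$;*

(ii) *$\rho\sim\rho(M)$.*

*Proof.* (i) Split each $\theta^j$ into adapted pieces with supports of diameter at most $\delta_0$. By Lemma 4.2(a), we may discard the terms in which two consecutive supports are more than $3\delta_0$ apart.

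In the remaining terms, a ball of radius $10\delta_0$, of some type $b_j<a$, contains $\operatorname{supp}\theta^j$ and the $3\delta_0$-neighbourhood of $\operatorname{supp}\theta^{j-1}$. By Lemma 4.2(b), we may replace $U(t_j)\varphi_j$ by
$$W_{b_j}\phi_j(|p|/M)U_0(t_j)W_{b_j}^*.$$
Since $(\mathrm I_a)$ holds for proper labels, each term takes the form
$$U_0(-t)B_lU_0(t_l)B_{l-1}\cdots U_0(t_1)B_0,\qquad B_j\in\mathcal A(\rho),\tag{5.1}$$
with frequency cutoffs between the factors. Lemma 5.2(a) applies.

(ii) If $M\le\Lambda$, use Lemma 5.4 and $M^2t\le C\Lambda^2$.

If $M\ge\Lambda$, then $\rho\sim\Lambda$ and $t\le C$. By Lemma 5.2(b), the operators $U_0(-t_j)U(t_j)\varphi_j\theta_\rho^{j-1}$ belong to $\mathcal A(\rho)$. The cutoff $\Phi(|p|/\Lambda M)$ can be inserted anywhere in $\mathcal C$. Statements $(\mathrm{II}_b)$ and $(\mathrm{II}_{b'})$ allow us to absorb the wave operators in the two outer factors. We again obtain (5.1), and apply Lemma 5.2(a) with frequency $\Lambda M$. ∎

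Each factor in such a product costs a power of $\Lambda$, so we can afford only boundedly many. The next lemma is the main step. It shows that boundedly many suffice, however close the wave comes to the origin.

**Lemma 5.6.** *Let $\theta\in C_0^\infty$ be adapted and of type $b'<a$, let $\varphi$ be a window, and let $r$ be large. Then $W^*\theta_r\varphi W_{b'}\in\mathcal A(r)$.*

*Proof.* **Step 1: decomposition by distance from the origin.** The support of $\theta$ lies in an annulus $c_1\le|x|\le C$. Let $c_2$ be a small constant, to be chosen, and put
$$\rho_j=2^{j-J}c_2r,\qquad\tau_j=\delta_0\rho_j/M,\qquad Q_j=U(\tau_j)(1-\chi_{\rho_j}),\qquad0\le j\le J.$$
Here $J=O(\log T)$ is such that $\rho_0\sim\rho(M)$. Set $Q_{-1}=U(\tau_0/2)$ and $E_j=Q_{j-1}^2-Q_j$.

Let $l_J$ be a large fixed integer, and define $S$ and $l_j$ by $S=l_J\tau_J=l_j\tau_j$. Telescoping gives
$$U(S)=Q_J^{l_J}+\sum_{j=0}^J\sum_{k=0}^{l_j-1}Q_{j-1}^{2(l_j-1-k)}E_jQ_j^k.\tag{5.2}$$
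We insert this in the identity
$$W^*\theta_r\varphi W_{b'}=U_0(-S-\sigma)\,W^*\,U(S)\,U(\sigma)\,\theta_r\varphi W_{b'}\tag{5.3}$$
and average over $\sigma\in[0,\tau_J]$.

For the term $Q_J^{l_J}$, Lemma 4.4 replaces $W^*$ by $\sum_\nu W_{b_\nu}^*\vartheta^\nu_L$, if $l_J$ is large in terms of $c_2$. Lemma 4.2 lets us insert windows and make all cutoffs compactly supported. So this term belongs to $\mathcal A(r)$ by Lemma 5.5(i).

**Step 2: the incoming part.** By Lemma 4.3(c), we may replace $E_j$ by $E_j\tilde\varphi$, with a window $\tilde\varphi$. On expansion, every term of $E_j$ contains a factor $\chi_{\rho_j}$ or $\chi_{\rho_{j-1}}$. Hence $E_j\tilde\varphi$ and its adjoint live in a window and in $|x|\le3\rho_j$.

Fix a large integer $k_0$, independent of $c_2$. If $c_2$ is small, the terms with $k<k_0$ are $\approx0$ by Lemma 4.2(a). For $k\ge k_0$ put $s=\sigma+(k-k_0)\tau_j$. Lemmas 4.3(b) and 4.4, for negative times, give
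$$U(-\sigma)(Q_j^*)^k\tilde\varphi E_j^*\approx\sum_\nu U_{b_\nu}(-s)\psi_{j\nu},\qquad \psi_{j\nu}=\vartheta^\nu_{L_j}(Q_j^*)^{k_0}\tilde\varphi E_j^*,\quad L_j\sim\rho_j.$$

The $\nu$-th term lives in $\Gamma_\nu$. In that term we may therefore replace $\theta$ by an adapted function $\theta^\nu$ that equals $\theta$ on $\Gamma_\nu$, is of both types $b_\nu$ and $b'$, and is supported in $y=x\cdot\omega_\nu\ge c_1/2$. By $(\mathrm I_a)$ for proper labels and Lemma 4.2(b),
$$D_\nu:=W_{b_\nu}^*\theta_r^\nu\varphi W_{b'}\in\mathcal A(r).$$

The operator $W_{b_\nu}$ commutes with $y$ and with $p\cdot\omega_\nu$. So Lemma 4.4(a) gives
$$\psi_{j\nu}^*W_{b_\nu}\approx\psi_{j\nu}^*W_{b_\nu}Z_{j\nu},\qquad Z_{j\nu}=z(y/L_j)\,m_\nu(p/M),$$
for suitable $z\in C_0^\infty((-3,3))$ and $m_\nu\in C_0^\infty(\{p\cdot\omega_\nu<-\frac12,\ |p|<2\})$. Taking adjoints above, we obtain
$$E_j\tilde\varphi\,Q_j^kU(\sigma)\theta_r\varphi W_{b'}\approx\sum_\nu\psi_{j\nu}^*W_{b_\nu}Z_{j\nu}U_0(s)D_\nu .\tag{5.4}$$

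Functions in the range of $D_\nu$ are supported in $c_1r/2\le y\le Cr$. For small $c_2$, free propagation shows that for all real $s$ and all $K$,
$$\|Z_{j\nu}U_0(s)D_\nu\|\le C_K(Mr+M^2|s|)^{-K}\quad\text{unless}\quad \frac{c_1r}{20M}\le s\le\frac{Cr}M.\tag{5.5}$$
We now fix $c_2$ so small, and then $l_J\ge12(k_0+1)$ so large, that this interval lies in $[\tau_J,S/3]$.

**Step 3: the outgoing part.** By (5.5), only the terms with $s\in[\tau_J,S/3]$ matter. For these, $l_j-1-k\ge k_0$. By Lemma 4.3(b), all but $2k_0$ of the factors $Q_{j-1}$ in (5.2) may be replaced by $U(\tau_j/2)$. By (5.4) and intertwining, the $(j,k)$ term of (5.3) becomes
$$\sum_\nu U_0(-s)B_{j\nu}Z_{j\nu}U_0(s)D_\nu,$$
where
$$B_{j\nu}=U_0(-(2k_0+1)\tau_j)\,W^*\,Q_{j-1}^{2k_0}E_j\tilde\varphi\,Q_j^{k_0}\,\vartheta^\nu_{L_j}W_{b_\nu}.$$

This operator does not depend on $k$ or $\sigma$. Lemma 4.4 again replaces $W^*$ in it by a sum of operators $W_{b_{\nu'}}^*\vartheta_L^{\nu'}$. Thus $B_{j\nu}\in\mathcal A(\rho_j)$, by Lemma 5.5(i) for $j\ge1$ and Lemma 5.5(ii) for $j=0$.

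**Step 4: summation over the collision time.** Almost every $s\in[\tau_J,S/3]$ arises from exactly $\tau_J/\tau_j$ pairs $(\sigma,k)$. Using (5.5) once more, we find that the averaged double sum is $\approx$
$$\sum_{j,\nu}\frac1{\tau_j}\int_{-\infty}^\infty U_0(-s)B_{j\nu}Z_{j\nu}U_0(s)D_\nu\,ds.\tag{5.6}$$

By (5.5), $\int\|Z_{j\nu}U_0(s)D_\nu\|\,ds$ is bounded by a fixed power of $T$. So, with an error $O(T^{-K})$, we may replace $B_{j\nu}z(y/L_j)\in\mathcal A(\rho_j)$ by an operator (2.4).

By Lemma 7.1, each term of (5.6) is then $D_\nu$ multiplied by a superposition of motions of mass $O(\Lambda^C\rho_j/(M\tau_j))=O(\Lambda^C)$. There are $O(\log T)$ terms, so (5.6) belongs to $\mathcal A(r)$. ∎

*Proof of Proposition 5.3.* We start with $(\mathrm{II}_a)$. With an error $O(T^{-K}\|f\|_\Sigma)$, we may replace $f$ by $\sum_M\varphi\chi_Rf$. Here $R$ is a large power of $T$, and the sum runs over $O(\log T)$ windows whose frequencies form a geometric progression. Indeed, the part $(1-\chi_R)f$ is controlled by $\|\langle x\rangle f\|$, the high frequencies by $\|\nabla f\|$, and the low frequencies by the dual of Lemma 2.2.

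For each $M$, take a dyadic $\rho\sim\rho(M)$. On $\operatorname{supp}\chi_R$, write $1$ as the sum of $\chi_\rho$ and $O(\log T)$ functions $\theta_r$, where $r\ge\rho$ is dyadic and $\theta$ is an adapted piece of $\chi_2-\chi$ of some type $b'<a$. We have
$$W^*\varphi\theta_r\approx\phi(|p|/M)\,(W^*\theta_r\tilde\varphi W_{b'})\,W_{b'}^*,$$
which is covered by Lemma 5.6 and $(\mathrm{II}_{b'})$.

For the central piece, Lemma 4.4 gives
$$W^*\varphi\chi_\rho\approx\sum_\nu U_0(-s_1)\Phi(|p|/M)\,W_{b_\nu}^*\,\vartheta^\nu_LU(s_1)\varphi\chi_\rho .$$
If $M\le\Lambda$, this belongs to $\mathcal B$ by the first part of Lemma 5.4, $(\mathrm{II}_{b_\nu})$, and $M^2s_1\le C\Lambda^2$. If $M\ge\Lambda$, it belongs to $\mathcal A(\rho)$ by the proof of Lemma 5.5(ii), which uses no type condition in that case. This proves $(\mathrm{II}_a)$.

For $(\mathrm I_a)$, split the frequency cutoff into one piece at frequencies $\le C\Lambda/r$ and $O(\log T)$ windows for which $r$ is large. The first piece is covered by Lemma 5.4, applied to $D=\theta_r\Phi(r\sqrt{H_{b'}}/\Lambda)$. This is permitted because $(\mathrm{II}_a)$ is now known.

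If exactly one of $b,b'$ equals $a$, the windows are covered by Lemma 5.6 or its adjoint. If $b=b'=a$ and $\theta$ vanishes near $0$, split $\theta$ into pieces of types $b''<a$. Each piece gives a product
$$(W^*\tilde\theta_r\tilde\varphi W_{b''})(W_{b''}^*\theta_r\varphi W)\in\mathcal A(r).$$

Finally, let $b=b'=a$ and let $\theta$ be any adapted function in $C_0^\infty$. It is constant near $0$. The decomposition in Lemma 4.4, applied to $\varphi\bar\theta_r$, gives
$$\theta_r\varphi\approx\theta_r\varphi Y,\qquad Y=U(-s_1)\sum_\nu\vartheta_L^\nu\,\tilde\varphi\,U(s_1),\qquad L\sim r.$$
By the previous case and Lemma 5.2(a), $W^*YW\in\mathcal A(r)$.

The operator $\varphi Y$ lives in $|x|\le Cr$. On that ball $\theta_r=\theta(0)+\theta'_r$, with $\theta'\in C_0^\infty$ adapted and zero near $0$. Thus
$$W^*\theta_r\varphi W\approx\big(\theta(0)\phi(|p|/M)+W^*\theta'_r\varphi W\big)\,W^*YW\in\mathcal A(r).\qquad∎$$

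*Proof of Theorem 2.* Use $(\mathrm{II}_a)$ with $k=0$, and choose $\kappa$ so small that $\Lambda^{C_0}\le T^\varepsilon$. Tensoring with the identity gives the assertion on $X$ for every $W_a$, with
$$\|\langle x^a\rangle f\|+\|p^af\|\quad\text{in place of}\quad\|f\|_\Sigma.\tag{5.7}$$
For the largest $a$ we have $W_a=W_+$. Complex conjugation gives the result for $W_-$. ∎

*Proof of Theorem 3.* We return to $X$, with $n=dN$. For $|t|\le2$, the Dyson series in Lemma 5.2(b) shows that $U_0(-t)U(t)$ is uniformly bounded on $L^1$, and (2.5) follows. By duality it remains to consider $t\ge2$.

Choose a real $\zeta\in C_0^\infty(X)$ whose translates by $\mathbb Z^n$ sum to $1$, and put
$$f_{y,k}=\zeta((p-k)/t)\,\delta_y,\qquad y\in X,\quad k\in t\mathbb Z^n.$$
Then $\|f_{y,k}\|_1\le C$ and $\|f_{y,k}\|\le Ct^{n/2}$. It suffices to prove, uniformly in $y,y'$, that
$$\sum_{k,k'}|I_{k,k'}|\le C_\varepsilon t^{-n/2+C\varepsilon},\qquad I_{k,k'}=\langle U(t)f_{y,k},f_{y',k'}\rangle.\tag{5.8}$$

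The Heisenberg derivative $\partial_s+i[H_b,\cdot]$ sends $\xi=(x-y-2sk)/t^2$ to $2\pi/t$, where $\pi=(p-k)/t$. It sends $\pi$ to $t^{-1}$ times a function that is bounded together with all its derivatives. Gronwall's inequality therefore gives, for every $b$,
$$\|\xi^\gamma\pi^{\gamma'}U_b(s)f_{y,k}\|\le C_{\gamma,\gamma'}t^{n/2},\qquad0\le s\le t.\tag{5.9}$$
Hence, for every $K$,
$$|I_{k,k'}|\le C_Kt^n(1+R)^{-K},\qquad R=\frac{|k-k'|}t+\frac{|y'-y-2tk|}{t^2}.$$
The terms with $R>t^\varepsilon$ contribute $O(t^{-n})$ to (5.8). There are $O(t^{2n\varepsilon})$ other terms. We fix one of them.

Let $K_0=2n+5$, and let $X^b$ be spanned by those $X^\alpha$ for which $|y^\alpha|+|k^\alpha|\le t^{K_0}$. By Duhamel's formula and (5.9),
$$\|(U(t)-U_b(t))f_{y,k}\|\le Ct^{n/2+4}\sum_{\beta\not\le b}\int_0^t\langle y^\beta+2sk^\beta\rangle^{-2}ds\le Ct^{n/2+5-K_0}.$$
For the last inequality, note that either $|k^\beta|\ge t^{K_0-1}/8$, or $|y^\beta+2sk^\beta|\ge t^{K_0}/2$ on $[0,t]$. So replacing $U$ by $U_b$ changes $I_{k,k'}$ by $O(t^{-n})$.

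The $X^b$ components of $y,k,y',k'$ are $O(t^{K_0+1})$. Thus the norms (5.7) of both wave packets, with $a=b$, are bounded by a fixed power of $t$. Apply Theorem 2 to $W_b$, with $T=t$ and $K$ large, and call the resulting operator $B$. Since $U_b(t)=W_bU_0(t)W_b^*$,
$$|I_{k,k'}|\le|\langle U_0(t)Bf_{y,k},Bf_{y',k'}\rangle|+Ct^{-n}\le Ct^{-n/2+2\varepsilon}.$$
This proves (5.8). ∎

## 6. Estimates for the spectral projections

In this section $H=H^a$ and $n=\dim X^a$.

*Proof of Lemma 2.1.* The translations used in Section 3 carry (2.1) over to $H_a$. Testing on functions that vary slowly in $x_a$, we get $H^a\ge-\delta\Delta$.

In particular $H^\alpha\ge0$. Since $d\le2$ and $V_\alpha\not\equiv0$, this forces $\int V_\alpha>0$ [Si]. On $\mathbb R^d$ we have the Hardy–Poincaré inequality $\|\langle y\rangle^{-d}(u-u_0)\|\le C\|\nabla u\|$, where $u_0$ is the mean of $u$ on the unit ball. It follows that
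$$c\|\langle y\rangle^{-d}u\|^2\le\int V_\alpha|u|^2+C\|\nabla u\|^2.$$
Summation over $\alpha\le a$ gives (2.2). This excludes eigenvalues $\le0$, and there are no positive eigenvalues by the Froese–Herbst theorem [FH1].

Put $w_a=\sum_{\alpha\le a}\langle x^\alpha\rangle^{-3}$. We claim that for every $\varepsilon>0$,
$$\|w_au\|\le\varepsilon\|H^{1/2}u\|+C_\varepsilon\|(H-\lambda)u\|,\qquad u\in H^2,\ \lambda\in\mathbb R.\tag{6.1}$$
We argue by induction on $a$, in the spirit of [FH2]. For $b<a$, the Fourier transform in $x_b$ extends (6.1) from $H^b$ to $H_b$ on $X^a$.

Take a smooth partition of unity $j_*+\sum_{b<a}j_b=1$ with the following properties. The function $j_*$ is supported in $|x|\le2$. Each $j_b$ is homogeneous of degree zero for $|x|\ge2$, and is supported where $|x|\ge1$ and $|x^\beta|\ge c|x|$ for all $\beta\not\le b$. Dilate this partition by $L\ge1$. By (2.2),
$$\|(w_a-w_b)j_bu\|+\|(H_b-\lambda)j_bu\|\le\|(H-\lambda)u\|+CL^{-1}\|H^{1/2}u\|.$$

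For $b\ne0$ we also have $\|H_b^{1/2}j_bu\|\le C\|H^{1/2}u\|$. Here $\|\langle x\rangle^{-1}u\|$ is controlled by (2.2) if $d=1$, and by Hardy's inequality if $d=2$, since then $n\ge4$. Taking $L$ large and using the induction hypothesis, we reduce (6.1) to the same inequality with $\|u\|_{L^2(|x|\le2L)}$ on the left.

If that inequality failed, there would be $u_k,\lambda_k$ with
$$\|u_k\|_{L^2(|x|\le2L)}=1,\qquad\|H^{1/2}u_k\|\le C,\qquad\|(H-\lambda_k)u_k\|\to0.$$
Let $\mathcal E\subset H^1_{\rm loc}$ be the completion of $C_0^\infty$ in the norm $\|H^{1/2}\cdot\|$. A subsequence converges weakly in $\mathcal E$ to some $u\neq0$. Testing against $C_0^\infty$ functions shows that $\lambda_k\to\lambda$ and $Hu=\lambda u$.

If $\lambda=0$, then $u$ is orthogonal to $C_0^\infty$ in $\mathcal E$, so $u=0$. If $\lambda\ne0$, then $|\lambda_k|\|u_k\|^2\le C+o(1)\|u_k\|$, so $u$ is an $L^2$ eigenfunction. Both cases are impossible, and (6.1) follows.

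For $M\le\|w_a\|_\infty/\varepsilon$ and $\eta$ small, (6.1) with $\lambda=M^2$ gives $\|w_aE\|\le3\varepsilon M$. For larger $M$ this is trivial. Finally, $i[H,A]-2H$ and $-\Delta-H$ are functions bounded by $Cw_a^2$. This proves (2.3). ∎

The next proof uses the compactness method of Avellaneda and Lin [AL]. For $d=1$, the total reflection exploited in [GG] appears in it as a Dirichlet condition on every collision plane.

*Proof of Lemma 2.2.* Write $[u]_r=r^{-n/2}\|u\|_{L^2(B(x_0,r))}$. We claim that for each $q\in(0,1)$ there is $R_q$ such that
$$[u]_{qr}\le2[u]_r+R_qr^2[Hu]_r\qquad\text{for all }x_0,\ r\ge R_q,\ u\in H^2.\tag{6.2}$$

Suppose that it fails for each $R_q=k$, with data $x_k,r_k,u_k$. Normalize $[u_k]_{qr_k}=1$ and put $v_k(x)=u_k(x_k+r_kx)$. For real $\theta\in C_0^\infty$ we have
$$\|H^{1/2}\theta u\|^2=\operatorname{Re}\langle\theta^2Hu,u\rangle+\|u\nabla\theta\|^2.$$
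Together with (2.2), this gives, for each $\theta$ supported in the open unit ball,
$$\|\nabla(\theta v_k)\|+\sum_\alpha r_k\|\langle x_k^\alpha+r_kx^\alpha\rangle^{-d}\theta v_k\|\le C_\theta.\tag{6.3}$$

Along a subsequence, $v_k\to v$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ on the unit ball. We may also assume that each plane $x^\alpha=-x_k^\alpha/r_k$ converges or escapes to infinity. Then $v$ is harmonic off the limiting planes.

If $d=2$, these planes have zero capacity, so $v$ is harmonic in the ball. If $d=1$, (6.3) shows that the transverse mean of $\int|\theta v_k|^2dx_\alpha$ over a slab of width $1/r_k$ around each plane is $O(1/r_k)$. So the trace of $v$ vanishes on each limiting plane.

In both cases $\Delta|v|^2=2|\nabla v|^2\ge0$ in the ball, so the means of $|v|^2$ increase with the radius. This contradicts $[u_k]_{qr_k}=1$ and $[u_k]_{r_k}\le1/2$, and proves (6.2).

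Let $\mathcal N(r)$ be the supremum of $[u]_r$ over all $x_0$ and all unit vectors $u$ in the range of $\mathbf 1(H\le M^2)$. Clearly $\mathcal N(r)\le r^{-n/2}$. The operator $H/M^2$ is a contraction on this range, so (6.2) gives
$$\mathcal N(qr)\le3\mathcal N(r)\qquad\text{for }R_q\le r\le R_q^{-1/2}M^{-1}.$$
Choose $q$ with $q^{-\varepsilon}\ge3$. Iteration yields $\mathcal N(1)\le C_\varepsilon M^{n/2-\varepsilon}$. The same bound applies to all $H^ju$, and local elliptic regularity completes the proof. ∎

## 7. Appendix I: Time averages along the free flow.

The change of variables by reflections used below is the one behind the two-body formulas in [Ya], [BS].

**Lemma 7.1.** *Let $m\in C_0^\infty(\mathbb R^n\setminus\{0\})$ and $r,M>0$. Let $B$ be an operator (2.4) on $\mathbb R^n$. Then*
$$\int_{-\infty}^\infty U_0(-s)\,B\,m(p/M)\,U_0(s)\,ds=\int\iota\,d\mu'(\iota),$$
*where $\mu'$ is a complex measure on the Euclidean group with*
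$$\|\mu'\|\le C\frac rM\int\|G_\lambda(r\,\cdot)\|_{W^{n,1}}\,d\mu .$$
*The time integral is the limit of its Gaussian regularizations, as a form on Schwartz functions. It agrees with the ordinary integral whenever that converges absolutely.*

*Proof.* By scaling, take $M=1$. Motions commute with $U_0$ and can be moved to the left of the $G_\lambda$. So it suffices to treat multiplication by one function $G$ with $\|G(r\,\cdot)\|_{W^{n,1}}\le1$. The Fourier kernel of the time integral is
$$c\,\hat G(\xi'-\xi)\,\delta(|\xi'|^2-|\xi|^2)\,m(\xi).\tag{7.1}$$
On fixed Schwartz functions and their images under motions, the regularized forms are bounded by $C\|G\|_1$. This justifies the superpositions used in this proof.

The Littlewood–Paley decomposition gives $G=\sum G_\ell$, over $\ell=r,r/2,\dots$, where $\hat G_\ell$ is supported in $|\xi|\le2/\ell$ and $\|G_\ell\|_1\le C\ell^n$. Each $G_\ell$ is a superposition, of mass $\|G_\ell\|_1$, of translates of the function with Fourier transform $\Phi(\ell|\xi|)$. Since $\sum\ell=2r$, it suffices to prove that $\|\mu'\|\le C\ell^{1-n}$ when $\hat G(\xi)=\Phi(\ell|\xi|)$.

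For $n=1$, only $\xi'=\pm\xi$ contribute to (7.1). The corresponding multipliers are constant multiples of $m(\xi)/|\xi|$ and $\Phi(2\ell\xi)m(\xi)/|\xi|$, whose inverse Fourier transforms are bounded in $L^1$.

For $n\ge2$, a partition of unity allows us to assume that $\xi\cdot e\ge c>0$ on $\operatorname{supp}m$, for some unit vector $e$. Let $\sigma_\omega$ be the reflection in $\omega^\perp$. Polar coordinates centred at $\sigma_e\xi$ give
$$\int F(\xi')\,\delta(|\xi'|^2-|\xi|^2)\,d\xi'=\frac12\int_{S^{n-1}}F(\sigma_\omega\sigma_e\xi)\,|2\omega\cdot\sigma_e\xi|^{n-2}\,d\omega .$$
Thus (7.1) is an integral over $\omega$ of rotations composed with the multipliers
$$m_\omega(\xi)=c\,\Phi\big(\ell|(\sigma_\omega\sigma_e-1)\xi|\big)\,|\omega\cdot\sigma_e\xi|^{n-2}\,m(\xi).$$

Let $\gamma$ be the angle between $\omega$ and $e$. Then $\|\sigma_\omega\sigma_e-1\|=2|\sin\gamma|$, and $|(\sigma_\omega\sigma_e-1)\xi|\ge2c|\sin\gamma|$ on $\operatorname{supp}m$. So $m_\omega=0$ unless $|\sin\gamma|\le C/\ell$, and these $\omega$ form a set of measure $O(\ell^{1-n})$.

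On this set the matrices $\ell(\sigma_\omega\sigma_e-1)$ are bounded. Also, $|u|^{n-2}$ agrees locally with the Fourier transform of an $L^1(\mathbb R)$ function. Hence $\|\check m_\omega\|_1\le C$, so each $m_\omega(p)$ is a superposition of translations of bounded mass. ∎
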